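\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Symmetry for the Lane-Emden system]{On radial symmetry for the Lane-Emden system beyond the Sobolev hyperbola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider positive solutions of
\[
-\Delta u=v^p,\qquad -\Delta v=u^q\qquad\text{in }\mr^n\setminus\{0\},\quad n\geq3,
\]
with no condition at the origin or at infinity. Combining an inequality for level intervals with a universal energy estimate, we show that radial symmetry, which holds on and below the Sobolev hyperbola, persists above it whenever
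\[
\max\Big\{\frac{2(p+1)}{pq-1},\frac{2(q+1)}{pq-1}\Big\}\geq n-3,
\]
and we list all solutions in this region. In dimension three this covers all exponents. We construct non-radial solutions showing that the number $n-3$ is sharp along the hyperbola. We also prove asymptotic symmetry at isolated singularities up to the Sobolev hyperbola of dimension $n-1$, without assuming any upper bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq3$. The positive solutions of
\begin{equation}\label{leequ}
-\Delta u=u^p,\qquad x\in\mr^n,
\end{equation}
are well understood up to the exponent $p_S=\frac{n+2}{n-2}$. Gidas and Spruck \cite{GS} showed that there are none for $1<p<p_S$, and Caffarelli, Gidas and Spruck \cite{CGS} showed that they are radial for $p=p_S$. The same papers describe isolated singularities. For $p_S<p<\frac{n+1}{n-3}$, where the upper limit is $\infty$ if $n=3$, Zou \cite{Z} proved radial symmetry, and Bidaut-V\'eron and V\'eron \cite{BV} found the behavior at an isolated singularity. Both of these results assume the bound $u\leq C|x|^{-2/(p-1)}$.

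This paper concerns the Lane-Emden system
\begin{equation}\label{lesys}
\begin{cases}
-\Delta u=v^p,\\
-\Delta v=u^q,
\end{cases}
\qquad p,q>0.
\end{equation}
Solutions are always classical. The pair $(p,q)$ is called subcritical, critical or supercritical according as $\frac1{p+1}+\frac1{q+1}$ is larger than, equal to or smaller than $1-\frac2n$. For $pq>1$ put
\[
\alpha=\frac{2(p+1)}{pq-1},\qquad \beta=\frac{2(q+1)}{pq-1},\qquad d=n-2-\alpha-\beta .
\]
The three cases then read $d<0$, $d=0$ and $d>0$. The system is preserved by the \emph{rescaling with center $x_0$ and scale $\lambda$},
\[
(u,v)\longmapsto\big(\lambda^\alpha u(x_0+\lambda x),\ \lambda^\beta v(x_0+\lambda x)\big).
\]
If $\max\{\alpha,\beta\}<n-2$, it has the singular solution $(u_*,v_*)=(U_*|x|^{-\alpha},V_*|x|^{-\beta})$, where the positive constants $U_*,V_*$ are determined by
\[
V_*^p=\alpha(n-2-\alpha)U_*,\qquad U_*^q=\beta(n-2-\beta)V_* .
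\]
If $d\geq0$, it has a positive radial entire solution $(u_0,v_0)$, by Lions \cite{Lions} and Serrin and Zou \cite{SZ2}.

The Lane-Emden conjecture states that no positive entire solution exists for subcritical pairs. Mitidieri \cite{M1} excluded radial ones (see also \cite{SZ1}). The conjecture is therefore the subcritical case of the following problem.

\begin{question}
For which $(p,q)$ is every positive entire solution of \eqref{lesys} radially symmetric?
\end{question}

Let us recall what is known. Serrin and Zou \cite{SZ1} and Pol\'a\v{c}ik, Quittner and Souplet \cite{PQS} proved the conjecture for $n=3$. Souplet \cite{S} treated the subcritical pairs with $\max\{\alpha,\beta\}>n-3$, and hence $n=4$. For $n\geq5$, Li, Li and Wei \cite{LLW} obtained the region $p,q\geq1$, $\frac1{p+1}+\frac1{q+1}\geq1-\frac2n+\frac4{n^2}$.

The full conjecture was recently proved by OpenAI \cite{O}, through a comparison of level intervals on parallel lines. Mitidieri \cite{M2} gave a second proof.

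For critical pairs, Guo, Hu, Peng and Yuan \cite{GHPY} then proved that every positive entire solution is a rescaling of $(u_0,v_0)$. Huang, Jiang, Zhou and Zhou \cite{HJZZ} proved that every positive solution in $\mr^n\setminus\{0\}$ with a non-removable singularity is radial about the origin.

All of these results for the system stop at the Sobolev hyperbola. Our main theorem crosses it in every dimension, and it allows a singular point.

\begin{theorem}\label{mainthm}
Let $n\geq3$ and $p,q>0$. Assume that
\begin{equation}\label{region}
\frac1{p+1}+\frac1{q+1}\geq1-\frac2n,\qquad\text{or}\qquad pq>1\ \text{ and }\ \max\{\alpha,\beta\}\geq n-3 .
\end{equation}
Then every positive solution $(u,v)$ of \eqref{lesys} in $\mr^n\setminus\{0\}$ is radially symmetric about some point. Moreover, the following holds.
\begin{enumerate}
\item[(i)] If $(p,q)$ is supercritical, then $(u,v)$ is either $(u_*,v_*)$ or a rescaling of $(u_0,v_0)$. This remains true on an open set of exponents containing all supercritical pairs with $\max\{\alpha,\beta\}\geq n-3$.
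\item[(ii)] If $(p,q)$ is subcritical, then necessarily $pq>1$ and $\max\{\alpha,\beta\}<n-2$. The pair $(|x|^\alpha u,|x|^\beta v)$ tends to $(U_*,V_*)$ at the origin, and it is either constant or tends to $(0,0)$ at infinity.
\end{enumerate}
\end{theorem}

\begin{remark}
The main new part is (i), and its proof uses no theorem from \cite{O,GHPY,HJZZ}. Part (ii) contains the Lane-Emden conjecture, but it takes the theorem of \cite{O} as an input. The critical case is quoted from \cite{GHPY,HJZZ}.

Condition \eqref{region} holds for all $p,q$ if $n=3$, and for all $p$ if $n=5$ and $q=1$. In particular, every positive solution of \eqref{leequ} in $\mr^3$ is radial. To our knowledge, this is new for $p>5$.
\end{remark}

If $\alpha+\beta\leq n-3$, the radial solution in $\mr^{n-1}$ is a non-radial solution in $\mr^n$. For all other exponents, symmetry is decided by the growth of the energy.

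\begin{theorem}\label{criterion}
Let $pq>1$ and $\alpha+\beta>n-3$. A positive solution of \eqref{lesys} in $\mr^n\setminus\{0\}$ is radially symmetric about some point if and only if
\begin{equation}\label{sublinear}
\liminf_{R\to\infty}\frac1R\int_{B_{4R}\setminus B_R}(u^{q+1}+v^{p+1})=0 .
\end{equation}
\end{theorem}

A critical pair with $\max\{\alpha,\beta\}>n-3$ has a full neighborhood in which \eqref{region} holds. The next theorem shows that the number $n-3$ cannot be lowered here. It also shows that the rate in \eqref{sublinear} is optimal.

\begin{theorem}\label{nonradial}
Let $(p_0,q_0)$ be a critical pair with $\max\{\alpha,\beta\}<n-3$. For every sufficiently small $\theta>0$, the system with exponents $(p_0+\theta,q_0+\theta)$ has a bounded positive entire solution which is periodic in $x_n$. It is not radial, and its energy in $B_R$ is comparable to $R$ as $R\to\infty$.
\end{theorem}

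For $p_0=q_0$ this gives non-radial solutions of \eqref{leequ} when $n\geq5$ and $p$ is slightly above $p_S$. Thus both answers to the Question occur in the region $n-3<\alpha+\beta<n-2$, $\max\{\alpha,\beta\}<n-3$. We do not determine the curve that separates them. For the local problem there is no such division.

\begin{theorem}\label{local}
Let $pq>1$, $\max\{\alpha,\beta\}<n-2$ and $\alpha+\beta>n-3$. Let $(u,v)$ be a positive solution of \eqref{lesys} in $B_2\setminus\{0\}$ whose singularity is not removable. Then $|x|^\alpha u$ and $|x|^\beta v$ lie between two positive constants near the origin, and
\[
u(x)=(1+o(1))\,\bar u(|x|),\qquad v(x)=(1+o(1))\,\bar v(|x|)\qquad\text{as }x\to0,
\]
where the bar denotes the spherical mean. If $(p,q)$ is not critical, then $(|x|^\alpha u,|x|^\beta v)\to(U_*,V_*)$ as $x\to0$.
\end{theorem}

For a single equation, this removes the upper bound assumed in \cite{BV}. The conclusion fails for $p=q=\frac{n+1}{n-3}$, where $\alpha+\beta=n-3$. Indeed, the non-constant solutions $\phi$ of the Yamabe equation on $\mathbb S^{n-1}$ give solutions $u=v=|x|^{-\alpha}\phi(x/|x|)$.

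We now describe the proofs and the plan of the paper. In Section \ref{sec:pre} we cut $u^q$ and $v^p$ into level intervals on parallel lines, and we bound the total attraction across a hyperplane by boundary terms. The sign of this attraction underlies continuous Steiner symmetrization \cite{Br,CHVY}, and it was brought to \eqref{lesys} in \cite{O}. It was used to detect symmetry in \cite{GHPY}, where sublinear energy growth is shown to force symmetry for bounded solutions with critical exponents. A related use for a quasilinear equation appears in \cite{XY}. Our form of the inequality holds for all exponents and needs no information at the singularity. It yields Theorem \ref{criterion}.

In Section \ref{sec:radial} we classify radial solutions by means of an explicit Lyapunov function. In Section \ref{sec:energy} we verify \eqref{sublinear} and prove Theorem \ref{mainthm}. There we start from the Sobolev inequalities on spheres used in \cite{SZ1,S}. To reach and pass the line $\max\{\alpha,\beta\}=n-3$, we replace the sphere by the boundary of a union of small balls that carry little mass. Theorems \ref{nonradial} and \ref{local} are proved in Sections \ref{sec:nonradial} and \ref{sec:local}.

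\section{Preliminaries and key estimates}\label{sec:pre}

If $pq\leq1$ or $\max\{\alpha,\beta\}\geq n-2$, the system has no positive supersolution in an exterior domain (see \cite{SZ1,AS}). Exchanging $u$ and $v$ if necessary, we therefore assume from now on that
\[
p\geq q,\qquad pq>1,\qquad 0<\beta\leq\alpha<n-2 .
\]
Note that $p\beta=\alpha+2$, $q\alpha=\beta+2$ and $(q+1)\alpha=(p+1)\beta=n-d$. We write
\[
f=v^p,\qquad g=u^q,\qquad M=u^{1/\alpha},
\]
and $K$ denotes the fundamental solution of $-\Delta$. The first four lemmas are essentially known (see \cite{M1,PQS,SZ1,S}). We include short proofs because a singular point is allowed.

\begin{lemma}\label{basic}
Let $(u,v)$ be a positive solution in $\Omega\setminus\{0\}$. Then \eqref{lesys} holds in $\Omega$ in the sense of distributions. If $B_{3r}(x)\subset\Omega$ and $B=B_r(x)$, then
\begin{gather}
\inf_Bu\geq cr^{2-n}\int_Bf,\qquad \inf_Bv\geq cr^{2-n}\int_Bg,\label{lower}\\
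\int_B(u+r^2f)\leq Cr^{n-\alpha},\qquad \int_B(v+r^2g)\leq Cr^{n-\beta},\label{mass}
\end{gather}
with constants depending only on $n,p,q$. If $\Omega=\mr^n$, then $u=K*f$ and $v=K*g$.
\end{lemma}

\begin{proof}
Both functions extend superharmonically to $\Omega$. Thus $-\Delta u=f+a\delta_0$ with $a\geq0$, and likewise for $v$. The Green function of $B_{3r}(x)$ gives \eqref{lower}, with $a$ added to $\int_Bf$ if $0\in B$. Hence $\inf_Bu\geq cr^2(\inf_Bv)^p$ and $\inf_Bv\geq cr^2(\inf_Bu)^q$. It follows that $\inf_Bu\leq Cr^{-\alpha}$ and $\inf_Bv\leq Cr^{-\beta}$.

The mean value inequality gives $\int_Bu\leq Cr^n\inf_Bu$, and the same for $v$. This proves \eqref{mass}. Also $a\leq Cr^{n-2-\alpha}$ for small $r$, so $a=0$. If $\Omega=\mr^n$, then $\inf u=\inf v=0$, and the Riesz representation gives the last claim.
\end{proof}

\begin{lemma}\label{comparison}
Let $(u,v)$ be a positive solution in $\mr^n\setminus\{0\}$ or in $B_2\setminus\{0\}$.
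\begin{enumerate}
\item[(a)] We have $v\leq Cu^{\beta/\alpha}$, and hence $v^{p+1}\leq Cu^{q+1}$ and $-\Delta u\leq CM^2u$. In the first case this holds everywhere, with $C=C(p,q)$. In the second case it holds in $B_1\setminus\{0\}$, with $C$ depending on the solution.
\item[(b)] If \textup{(a)} and $M\leq L/r$ hold in $B_{3r}(x)$, then $u+r|\nabla u|\leq C_L\inf_{B_r(x)}u$ in $B_r(x)$. The same is true for $v$.
\item[(c)] If $|x|^\alpha u\to0$ as $x\to0$, the singularity is removable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\sigma=\beta/\alpha\leq1$, $l=\sigma^{-1/(p+1)}$ and $w=v-lu^\sigma$. Then $\Delta w\geq l\sigma u^{\sigma-1}v^p-u^q$, which is non-negative where $w\geq0$. So $w_+$ is subharmonic off the origin. By \eqref{mass}, $w_+\leq C|x|^{-\beta}$ near the origin, and also near infinity in the first case. Since $0<\beta<n-2$, the maximum principle gives $w_+=0$ in the first case. In the second case it shows that $w_+$ is bounded in $B_1$, which suffices because $\inf_{B_1}u>0$.

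(b) The estimate for $u$ follows from the Harnack inequality and gradient estimates, since $0\leq-\Delta u\leq C_Lr^{-2}u$. Then \eqref{lower} gives $r^2g\leq C_L\inf_{B_r(x)}v$ in $B_{2r}(x)$, and the estimate for $v$ follows.

(c) Let $0<\gamma<\alpha$. Near the origin, $|x|^{-\gamma}$ and $|x|^{-\alpha}$ are positive strict supersolutions of $-\Delta-CM^2$. By comparison, $u\leq C_\gamma|x|^{-\gamma}+\varepsilon|x|^{-\alpha}$ there for every $\varepsilon>0$. Let $\varepsilon\to0$ and take $\gamma$ small. Then $f,g\in L^{2n}$ near the origin, and elliptic regularity applies.
\end{proof}

\begin{lemma}[Rellich-Pohozaev identity]\label{pohozaev}
For a solution of \eqref{lesys}, the vector field
\begin{align*}
W={}&(x\cdot\nabla u)\nabla v+(x\cdot\nabla v)\nabla u+\Big(\frac{u^{q+1}}{q+1}+\frac{v^{p+1}}{p+1}-\nabla u\cdot\nabla v\Big)x\\
&+\Big(n-2-\frac n{p+1}\Big)u\nabla v+\frac n{p+1}v\nabla u
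\end{align*}
satisfies $\operatorname{div}W=-\frac{2d}{n-d}\,u^{q+1}$.
\end{lemma}

\begin{proof}
The first line has divergence $\frac n{q+1}u^{q+1}+\frac n{p+1}v^{p+1}-(n-2)\nabla u\cdot\nabla v$. Add the divergence of the second line, and use $n-2-\frac n{p+1}-\frac n{q+1}=\frac{2d}{n-d}$.
\end{proof}

\begin{lemma}[Doubling]\label{doubling}
Let $\Phi$ be positive and continuous on a compact set $S$ with $y\in S\subset\overline{B_\delta(y)}$. There are $x\in S$ and $\sigma>0$ such that $B_{2\sigma}(x)\subset B_\delta(y)$, $2\sigma\Phi(x)\geq\delta\Phi(y)$, and $\Phi\leq2\Phi(x)$ on $S\cap B_\sigma(x)$.
\end{lemma}

\begin{proof}
Let $x$ maximize $(\delta-|x-y|)\Phi(x)$ on $S$, and put $2\sigma=\delta-|x-y|$.
\end{proof}

We turn to the key estimates. Fix a unit vector $e$. For a bounded interval $I$ on a line parallel to $e$, let $m(I)$ be the $e$-coordinate of its midpoint. For two such intervals on different lines, put
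\[
F(I,J)=\int_I\int_J\partial_eK(x-y)\,\ud y\,\ud x=-F(J,I).
\]

\begin{lemma}[see \cite{CHVY,O}]\label{sign}
If $m(I)>m(J)$, then $F(I,J)<0$.
\end{lemma}

\begin{proof}
Let $2a$ and $2b$ be the lengths of $I$ and $J$, and let $h=m(I)-m(J)$. On the two lines, $K(x-y)=k((x-y)\cdot e)$, where $k$ is even and strictly decreasing on $[0,\infty)$. The function $k_b=k*\mathbf 1_{(-b,b)}$ has the same two properties. Hence $F(I,J)=k_b(h+a)-k_b(h-a)<0$.
\end{proof}

Let $(u,v)$ be a positive solution in $\Omega\setminus\{0\}$, and let $\overline{B_r}\subset\Omega$. For $z\in e^\perp\setminus\{0\}$ and $t>0$, we call the components of
\[
\{x\in B_r\cap(z+\mr e):g(x)>t\}
\]
the \emph{$g$-intervals} of level $t$. Let $\mu_g$ be the measure on $g$-intervals obtained by summing over components and integrating with respect to $\ud t\,\ud z$. The endpoints of the component through $x$ are semicontinuous in $(x,t)$, so all sets below are measurable. By the layer cake formula,
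\[
\int\Big(\int_I\varphi\Big)\ud\mu_g(I)=\int_{B_r}g\varphi .
\]
We define $f$-intervals and $\mu_f$ in the same way.

The functions $h_1=u-K*(f\mathbf 1_{B_r})$ and $h_2=v-K*(g\mathbf 1_{B_r})$ are harmonic in $B_r$ and belong to $C^1(\overline{B_r})$. Hence
\[
\mathcal E(r)=\int_{\partial B_r}(u^{q+1}+v^{p+1})+\int_{B_r}\big(g|\nabla h_1|+f|\nabla h_2|\big)
\]
is finite, however singular the solution may be at the origin.

\begin{proposition}\label{force}
For $\ell\in\mr$, let $S_\ell$ be the set of pairs $(I,J)$ such that $\ell$ lies strictly between $m(I)$ and $m(J)$. Then
\begin{equation}\label{forceineq}
\iint_{S_\ell}|F(I,J)|\,\ud\mu_g(I)\,\ud\mu_f(J)\leq\mathcal E(r).
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\ell>0$. The case $\ell<0$ follows on replacing $e$ by $-e$, and then the case $\ell=0$ follows from Fatou's lemma.

Let $g^+(x)$ be the measure of the set of levels $t$ for which $x$ lies in a $g$-interval with $m(I)>\ell$. Then $0\leq g^+\leq g$. Since $g>t$ at the midpoint of such an interval, $g^+$ is also bounded by the maximum of $g$ on $\overline{B_r}\cap\{x\cdot e\geq\ell\}$, which is finite. Define $f^+$ in the same way. As $g^+,f^+$ are bounded and $f,g\in L^1(B_r)$, Fubini's theorem gives the absolutely convergent expressions
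\begin{align*}
\int_{B_r}g^+\partial_e(u-h_1)&=\iint_{\{m(I)>\ell\}}F(I,J)\,\ud\mu_g(I)\,\ud\mu_f(J),\\
\int_{B_r}f^+\partial_e(v-h_2)&=\iint_{\{m(J)>\ell\}}F(J,I)\,\ud\mu_g(I)\,\ud\mu_f(J).
\end{align*}
Add these identities. The pairs with both midpoints larger than $\ell$ cancel. By Lemma \ref{sign}, each remaining pair contributes $-|F(I,J)|$. So the left side of \eqref{forceineq} is at most
\[
\Big|\int_{B_r}g^+\partial_eu\Big|+\Big|\int_{B_r}f^+\partial_ev\Big|+\int_{B_r}\big(g|\nabla h_1|+f|\nabla h_2|\big).
\]

Let $I$ be a $g$-interval of level $t$. We have $u=t^{1/q}$ at an endpoint inside $B_r$, and $u\geq t^{1/q}$ at an endpoint on $\partial B_r$. Thus $|\int_I\partial_eu|$ is at most the sum of the values of $u$ at those endpoints which lie on $\partial B_r$. A point $x\in\partial B_r$ is an endpoint of at most one interval of each level $t\leq g(x)$, and of no interval of higher level. Therefore
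\[
\Big|\int_{B_r}g^+\partial_eu\Big|\leq\int\Big|\int_I\partial_eu\Big|\,\ud\mu_g(I)\leq\int_{\partial B_r}gu .
\]
The same argument applies to $f^+\partial_ev$.
\end{proof}

Under a rescaling with scale $\lambda$, both sides of \eqref{forceineq} are multiplied by $\lambda^{1-d}$. This is the source of the condition $d<1$, that is, $\alpha+\beta>n-3$.

\begin{proposition}\label{rigidity}
Let $(u_k,v_k)$ be rescalings of $(u,v)$ with centers $x_k$ and scales $\lambda_k$. Suppose that there are radii $r_k$ such that the balls $\lambda_k^{-1}(B_{r_k}-x_k)$ exhaust $\mr^n$ and $\lambda_k^{1-d}\mathcal E(r_k)\to0$. Suppose also that $(u_k,v_k)\to(U,V)\not\equiv(0,0)$ locally uniformly outside a closed countable set $\Sigma$. Then, for some $x_0$, the pair $(U,V)$ extends to a positive solution in $\mr^n\setminus\{x_0\}$ which is radial about $x_0$.
\end{proposition}

\begin{proof}
By the strong maximum principle, $(U,V)$ is a positive solution in the connected set $\mr^n\setminus\Sigma$. It satisfies \eqref{mass} by Fatou's lemma. Hence, for each $x$,
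\[
\int_{\mathbb S^{n-1}}\frac1R\int_R^{2R}(U+V)(x+se)\,\ud s\,\ud e\to0\qquad\text{as }R\to\infty .
\]
By Fatou's lemma and Fubini's theorem, almost every direction $e$ has the following property. Almost every line parallel to $e$ misses $\Sigma$, and $\liminf(U+V)=0$ at both of its ends.

Fix such a direction and consider only such lines. All components of $\{U^q>t\}$ and $\{V^p>t\}$ on them are bounded. Call a component \emph{regular} if the derivative along the line is non-zero at both endpoints. By Sard's theorem, on each line all components are regular for almost every $t$.

Suppose that a regular component $I$ for $U^q$ and a regular component $J$ for $V^p$ satisfy $m(I)\neq m(J)$. Let $\ell$ be the mean of these two numbers. Consider lines and levels close to those of $I$ and $J$. For large $k$, the functions $u_k^q$ and $v_k^p$ have intervals there whose endpoints are close to those of $I$ and $J$. These pairs belong to $S_\ell$. By Lemma \ref{sign} and continuity, $|F|\geq c>0$ on a set of such pairs of measure at least $c$, with $c$ independent of $k$. This contradicts the rescaled form of \eqref{forceineq}.

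So all regular components have the same midpoint coordinate $\ell(e)$. Disjoint intervals on one line have different midpoints. Hence, on almost every line, $U$ and $V$ are non-increasing functions of $|x\cdot e-\ell(e)|$.

It remains to see that the hyperplanes $\{x\cdot e=\ell(e)\}$ have a common point. Let $\Phi=U*\exp(-|x|^2)$. By the layer cake formula on each line, $\partial_e\Phi(x)=0$ if and only if $x\cdot e=\ell(e)$. Let $x_0$ be the intersection of the hyperplanes for $n$ independent admissible directions. Then $\nabla\Phi(x_0)=0$, so $x_0$ lies on all the hyperplanes. Thus $U$ and $V$ are invariant under almost every reflection fixing $x_0$, and they are radial. Every sphere about $x_0$ contains points outside $\Sigma$, so the radial profiles solve the system on $(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
A solution which is radial about $x_0$ is radially decreasing. By \eqref{mass}, it satisfies $u\leq C|x-x_0|^{-\alpha}$ and $v\leq C|x-x_0|^{-\beta}$. So the integral in \eqref{sublinear} is $O(R^d)$, and $d<1$.

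For the converse, we integrate $\mathcal E(r)$ over $2R<r<4R$. By Lemma \ref{basic},
\[
|\nabla h_1(x)|\leq\int_{|y|\geq r}|\nabla K(x-y)|f(y)\,\ud y .
\]
For $x\in B_R$ this is at most $CR^{-\alpha-1}$, by \eqref{mass} on dyadic balls. Also $\int_{B_R}g\leq CR^{n-2-\beta}$. Now let $R\leq|x|<4R$. The set of $r$ with $|x|<r\leq|y|$ has length at most $|x-y|$, and
\[
\int|x-y|\,|\nabla K(x-y)|f(y)\,\ud y=(n-2)u(x).
\]
The term with $h_2$ is treated in the same way. We obtain
\[
\int_{2R}^{4R}\mathcal E(r)\,\ud r\leq(n-1)\int_{B_{4R}\setminus B_R}(u^{q+1}+v^{p+1})+CR^d .
\]
Hence \eqref{sublinear} gives radii $r_k\to\infty$ with $\mathcal E(r_k)\to0$. Apply Proposition \ref{rigidity} with $x_k=0$ and $\lambda_k=1$.
\end{proof}

\section{Choice of a Lyapunov function}\label{sec:radial}

Our next task is to list the radial solutions.

\begin{proposition}\label{radial}
Let $(u,v)$ be a positive solution in $\mr^n\setminus\{0\}$ which is radial about the origin and different from $(u_*,v_*)$.
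\begin{enumerate}
\item[(a)] If $d<0$, then $(r^\alpha u,r^\beta v)$ tends to $(U_*,V_*)$ as $r\to0$, and to $(0,0)$ as $r\to\infty$.
\item[(b)] If $d>0$, then $(u,v)$ is entire, and $(r^\alpha u,r^\beta v)\to(U_*,V_*)$ as $r\to\infty$.
\item[(c)] If $(u,v)$ is entire, it is a rescaling of $(u_0,v_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a=n-2-\alpha$, $b=n-2-\beta$, $t=\log r$, and
\[
U=r^\alpha u,\qquad V=r^\beta v,\qquad \xi=-r^{\alpha+1}u',\qquad \eta=-r^{\beta+1}v' .
\]
By Lemma \ref{basic}, these four functions are positive and bounded. They satisfy
\[
\dot U=\alpha U-\xi,\qquad \dot\xi=V^p-a\xi,\qquad \dot V=\beta V-\eta,\qquad \dot\eta=U^q-b\eta .
\]
The only non-negative equilibria are $0$ and $E_*$, where $U=U_*$, $V=V_*$, $\xi=\alpha U_*$ and $\eta=\beta V_*$. Let
\[
H=\xi\eta-a\xi V-b\eta U+\frac{V^{p+1}}{p+1}+\frac{U^{q+1}}{q+1}.
\]
Since $a-\beta=b-\alpha=d$, we have
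\[
\dot H=\dot\xi(\eta-aV+\dot V)+\dot\eta(\xi-bU+\dot U)=-d\,(V\dot\xi+U\dot\eta).
\]
We therefore choose
\[
\mathcal L=H+d\int_0^\xi(as)^{1/p}\,\ud s+d\int_0^\eta(bs)^{1/q}\,\ud s,
\]
which satisfies
\[
\dot{\mathcal L}=-d\Big[\big(V-(a\xi)^{1/p}\big)(V^p-a\xi)+\big(U-(b\eta)^{1/q}\big)(U^q-b\eta)\Big].
\]

Let $d\neq0$. The bracket is non-negative, and it vanishes only where $\dot\xi=\dot\eta=0$. So $\mathcal L$ is monotone, and a non-negative solution along which $\mathcal L$ is constant is an equilibrium. In particular, all limits of time translates of our orbit as $t\to\pm\infty$ are equilibria. Moreover,
\[
\mathcal L(E_*)=\alpha\beta U_*V_*\,\frac{1-pq}{(p+1)(q+1)}<0=\mathcal L(0).
\]
Thus a non-constant orbit runs from $E_*$ to $0$ if $d<0$, and from $0$ to $E_*$ if $d>0$. Together with Lemma \ref{comparison}(c), this proves (a) and (b).

For (c), rescale so that $u(0)=u_0(0)$. If $v(0)>v_0(0)$, the radial equations show that $u-u_0$ decreases and $v-v_0$ increases for all $r>0$. This is impossible, since $v$ and $v_0$ tend to zero. The opposite inequality is excluded in the same way. So the initial data agree, and the solutions coincide.
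\end{proof}

When $d=0$, Hulshof and van der Vorst \cite{HV} proved that $r^{n-2}u_0(r)$ has a positive finite limit at infinity (recall that $p\geq q$). Since $r^{n-1}u_0'$ is monotone, it follows that
\begin{equation}\label{decay}
u_0(r)\asymp(1+r)^{2-n},\qquad \lim_{r\to\infty}\frac{-ru_0'(r)}{u_0(r)}=n-2\qquad(d=0).
\end{equation}

\section{Energy estimate and proof of main theorem}\label{sec:energy}

Fix a supercritical pair $(p_0,q_0)$ with $p_0\geq q_0$ for which $\alpha\geq n-3$. We consider pairs $p\geq q$ in a small neighborhood of it, so that $0<d<1$. All constants below are uniform in this neighborhood. Put
\[
b=1+\frac{pq-1}{n-1}\,(n-3-\alpha)_+=\max\Big\{1,\ pq-\frac{2p(q+1)}{n-1}\Big\}.
\]
This number depends continuously on $(p,q)$ and equals $1$ at $(p_0,q_0)$. In the next two lemmas, $(u,v)$ is any rescaling of a positive solution in $\mr^n\setminus\{0\}$ whose singular point lies outside $B_4$. We write
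\[
\nu(G)=\int_Gu^{q+1},\qquad Q=u^{q+1}+(u+|\nabla u|)(v+|\nabla v|).
\]

\begin{lemma}\label{sphere}
For every $\varepsilon>0$ there are $\delta>0$ and $C_\varepsilon$ with the following property. If $\int_{B_3}f\leq\delta$, then for some $t\in(1,2)$,
\[
\int_{\partial B_t}Q\leq\varepsilon\,\nu(B_3)^b+C_\varepsilon .
\]
\end{lemma}

\begin{proof}
Put $E=\nu(B_3)$, and define $\vartheta$, $s$ and $\tau$ by
\[
\vartheta=\frac{b(p+1)}{p(q+1)},\qquad \frac1s=1-\frac\vartheta{p+1},\qquad \frac2\tau=\frac1s+\frac1{q+1}.
\]
Since $p_0q_0>1$, the number $\vartheta$ stays below a constant less than $1$. In particular $s,\tau\in(1,\infty)$. Interpolation between $L^1$ and $L^{(p+1)/p}$, together with Lemma \ref{comparison}(a), gives $\|f\|_{L^s(B_3)}\leq C\delta^{1-\vartheta}E^{b/(q+1)}$. By \eqref{mass} and interior elliptic estimates,
\[
\|u\|_{W^{2,s}(B_2)}\leq CA_1,\qquad \|v\|_{W^{2,(q+1)/q}(B_2)}\leq CA_2,
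\]
where $A_1=1+\delta^{1-\vartheta}E^{b/(q+1)}$ and $A_2=1+E^{q/(q+1)}$. By Fubini's theorem, there is $t\in(1,2)$ such that $u$, $v$ and their derivatives up to order two obey the same bounds on $\partial B_t$.

The definition of $b$ gives $\frac1s-\frac1{q+1}\leq\frac2{n-1}$. On the sphere $\partial B_t$ we therefore have the embeddings
\[
W^{2,s}\subset L^{q+1},\qquad W^{1,s}\subset L^\tau,\qquad W^{1,(q+1)/q}\subset L^{\tau/(\tau-1)} .
\]
By the inequalities of H\"older and Young, for $\delta\leq1$,
\[
\int_{\partial B_t}Q\leq C(A_1^{q+1}+A_1A_2)\leq C\delta^{1-\vartheta}E^b+C_\delta .
\]
It remains to take $\delta$ small.
\end{proof}

We now remove the assumption that the mass of $f$ is small.

\begin{lemma}\label{feedback}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $(p,q)$ sufficiently close to $(p_0,q_0)$,
\[
\nu(B_1)\leq\varepsilon\,\nu(B_3)^b+C_\varepsilon .
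\]
\end{lemma}

\begin{proof}
Take $\delta$ from Lemma \ref{sphere}. For $\rho\leq1/4$, call a point $z\in B_2$ \emph{$\rho$-heavy} if
\[
\int_{B_{3\rho}(z)}f>\delta\rho^{n-2-\alpha}.
\]
At such a point, two applications of \eqref{lower} give $f\geq c_\delta\rho^{-\alpha-2}$ in $B_\rho(z)$. Let $T_\rho$ be the set of $r\in(1,2)$ for which $\partial B_r$ contains a $\rho$-heavy point. If $|T_\rho|\geq1/2$, there are at least $1/(8\rho)$ disjoint balls $B_\rho(z)$ with $\rho$-heavy centers. In that case
\[
\big|\{x\in B_3:f(x)\geq c_\delta\rho^{-\alpha-2}\}\big|\geq c\rho^{n-1}.
\]
Suppose that this happens for all $\rho=2^{-j}$ with $2\leq j\leq N$, and that $\alpha\geq n-3-1/N$. Then \eqref{mass} and the layer cake formula give
\[
C\geq\int_{B_3}f\geq c_\delta'\sum_{j=2}^N2^{j(\alpha+3-n)}\geq\frac{c_\delta'}2(N-1).
\]
Fix $N=N(\delta)$ so large that this is false. Shrink the neighborhood so that $\alpha\geq n-3-1/N$ and $b\leq1+1/N$. We then obtain $\rho\in[2^{-N},1/4]$ with $|T_\rho|<1/2$.

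Put $E=\nu(B_3)$. By Fubini's theorem, there is $r\in(1,2)\setminus T_\rho$ such that
\begin{equation}\label{shell}
\nu\big(\{x:\big||x|-r\big|<3\rho\}\big)\leq12\rho E .
\end{equation}
Let $Z$ be a maximal $\rho$-separated subset of $\partial B_r$. No point $z\in Z$ is $\rho$-heavy, so Lemma \ref{sphere} applies to the rescaling with center $z$ and scale $\rho$. It gives $\rho_z\in(\rho,2\rho)$ with
\[
\int_{\partial B_{\rho_z}(z)}Q\leq\rho^{d-1}\Big(\varepsilon\big(\rho^{-d}\nu(B_{3\rho}(z))\big)^b+C_\varepsilon\Big).
\]
Let $G=B_r\cup\bigcup_{z\in Z}B_{\rho_z}(z)$. The small balls cover $\partial B_r$, so $\partial G$ lies in the union of the small spheres. In $B_3$ we have $|W|\leq CQ$. The balls $B_{3\rho}(z)$ have bounded overlap, so \eqref{shell} gives $\sum_z\nu(B_{3\rho}(z))^b\leq C\rho E^b$. Integrating the identity of Lemma \ref{pohozaev} over $G$, we find
\[
\nu(B_1)\leq C\sum_{z\in Z}\int_{\partial B_{\rho_z}(z)}Q\leq C\varepsilon\rho^{-d(b-1)}E^b+CC_\varepsilon\rho^{d-n}.
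\]
Here $\rho^{-d(b-1)}\leq2$ and $\rho\geq2^{-N}$. The lemma follows after renaming $\varepsilon$.
\end{proof}

\begin{proposition}\label{energy}
For $(p,q)$ in a neighborhood of $(p_0,q_0)$, every positive solution in $\mr^n\setminus\{0\}$ satisfies
\[
\int_{B_{4R}\setminus B_R}(u^{q+1}+v^{p+1})\leq CR^d\qquad\text{for all }R>0 .
\]
\end{proposition}

\begin{proof}
Let $N_0$ be such that $B_3$ is covered by $N_0$ balls of radius $1/2$ with centers in $B_3$. Apply Lemma \ref{feedback} with $\varepsilon=1/(8N_0)$, and put $\Lambda=2C_\varepsilon$. Shrink the neighborhood so that $(N_0\Lambda)^{b-1}\leq2$.

Let $D$ be a closed ball not containing the origin. We claim that $\rho^{-d}\nu(B_\rho(x))<\Lambda$ whenever $B_{6\rho}(x)\subset D$. This holds for small $\rho$, since $u$ is bounded on $D$. If the claim fails, then by compactness it fails for a ball $B_\rho(x)$ of smallest radius. The claim does hold for the balls $B_{\rho/2}(y)$ with $y\in B_{3\rho}(x)$. Hence $\rho^{-d}\nu(B_{3\rho}(x))\leq N_0\Lambda$. Lemma \ref{feedback}, applied with center $x$ and scale $\rho$, gives
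\[
\Lambda\leq\varepsilon(N_0\Lambda)^b+C_\varepsilon\leq\tfrac34\Lambda,
\]
which is absurd. The proposition follows from the claim, a covering of the annulus, and Lemma \ref{comparison}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For the supercritical pairs covered by Proposition \ref{energy}, condition \eqref{sublinear} holds because $d<1$. By Theorem \ref{criterion}, the solution is radial about some point. If it is singular there, that point is the origin. Part (i) now follows from Proposition \ref{radial}.

Let $d<0$. We claim that $|x|M(x)$ is bounded, and we argue as in \cite{PQS}. Suppose that $|y_k|M(y_k)\to\infty$. Apply Lemma \ref{doubling} to $M$ on $\overline{B_{|y_k|/2}(y_k)}$. Rescale about the resulting points $x_k$ with scales $1/M(x_k)$. By Lemma \ref{comparison}(a), a subsequence converges to a positive entire solution, which contradicts \cite{O}. So the claim holds, and it implies \eqref{sublinear}. Theorem \ref{criterion} and Proposition \ref{radial}(a) give symmetry and (ii).

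For $d=0$, symmetry is given by the results of \cite{GHPY} and \cite{HJZZ} stated in the introduction.
\end{proof}

\section{Construction of non-radial solutions}\label{sec:nonradial}

Here we prove Theorem \ref{nonradial}. The solutions are periodic chains of copies of $(u_0,v_0)$, and the exponent is treated as an unknown. For a single equation, a slightly supercritical exponent balances the interaction of bubbles in \cite{DFM}, and lattices of bubbles appear in \cite{LWX}.

In this section $\alpha$ and $\beta$ refer to $(p_0,q_0)$, where $p_0\geq q_0$, and hence $p_0>1$. We write $(U,V)=(u_0,v_0)$, $p=p_0+\theta$ and $q=q_0+\theta$. We use the non-degeneracy theorem of Frank, Kim and Pistoia \cite{FKP}. It states that every solution of
\[
-\Delta\phi=p_0V^{p_0-1}\psi,\qquad -\Delta\psi=q_0U^{q_0-1}\phi
\]
tending to zero at infinity is a linear combination of the pairs $(\partial_iU,\partial_iV)$ and
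\[
(Z_1,Z_2)=(\alpha U+x\cdot\nabla U,\ \beta V+x\cdot\nabla V).
\]

Let $X_s$ be the space of continuous functions on $\mr^n$ which are even in each variable and satisfy $\|w\|_s=\sup(1+|x|)^s|w|<\infty$. By \eqref{decay} and Lemma \ref{comparison}, we have $U,Z_1\in X_{n-2}$ and $V,Z_2\in X_{(n-2)\beta/\alpha}$. Since $p_0q_0>1$ and $\beta\leq\alpha<n-3$, we can choose $\sigma\in(\alpha,n-3)$ and $\beta<\tau<\tau'<n-3$ such that, for small $|\theta|$,
\[
\tau<(n-2)\beta/\alpha,\qquad p\tau>\sigma+2,\qquad q\sigma>\tau'+2 .
\]

\medskip
\noindent{\bf Step 1: the periodic potential.}
Let $L\geq2$ and $w\in X_{s+2}$ with $0<s<n-3$. Let $w^L$ be the function which is $L$-periodic in $x_n$ and equals $w$ on the slab $|x_n|\leq L/2$. Fix a smooth even function $\chi\geq0$ which equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-\frac34,\frac34]$. Put
\[
K_Lw=\chi(x_n/L)\,K*w^L,\qquad K_\infty w=K*w .
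\]
Suppose that $\|w\|_{s+2}\leq1$, and let $x=(x',x_n)$ with $|x_n|\leq3L/4$. The central slab contributes at most $C(1+|x|)^{-s}$ to $|K*w^L|(x)$. Its two neighbors contribute at most $C(L+|x|)^{-s}$. Summing the kernel over all other slabs, we bound their contribution by
\[
\frac CL\int_{|y_n|\leq L/2}(L+|x'-y'|)^{3-n}|y|^{-s-2}\,\ud y\leq C(L+|x|)^{-s}.
\]
The last inequality is where $s<n-3$ is needed. Thus $K_L:X_{s+2}\to X_s$ is bounded uniformly in $L$. Also $K_Lw\to K_\infty w$ on compact sets as $L\to\infty$, uniformly for $\|w\|_{s+2}\leq1$.

For $v\in X_\tau$ and $2\leq L\leq\infty$, define
\[
T_L(v,\theta)=K_L\big((K_L|v|^p)^q\big).
\]
Bounded sets are mapped to locally equicontinuous sets which are bounded in $X_{\tau'}$, uniformly in $L$. Such sets are precompact in $X_\tau$. It follows that $T_L(v,\theta)\in X_\tau$ depends continuously and compactly on $(L,v,\theta)$. It also follows that $T_L\to T_\infty$ uniformly on bounded sets.

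\medskip
\noindent{\bf Step 2: linearization.}
We check that $T_\infty$ is Fr\'echet differentiable at $(V,0)$, even if $q_0<1$. Let $N(v,\theta)=(K*|v|^p)^q$. By Minkowski's inequality,
\[
\big|(K*|v|^p)^{1/p}-(K*V^p)^{1/p}\big|\leq C\|v-V\|_\tau(1+|x|)^{-\sigma/p}.
\]
Moreover, $V^p$ decays like a power larger than $n$. So $K*V^p\asymp(1+|x|)^{2-n}$ and $|K*(V^p\log V)|\leq C(1+|x|)^{2-n}$. Since $pq>1$, these facts give, near $(V,0)$,
\[
\|N(v,\theta)-N(V,0)\|_{\tau'+2}\leq C(\|v-V\|_\tau+|\theta|).
\]
As a map into $C(\overline{B_R})$, $N$ is differentiable at $(V,0)$ for every $R$, because $p_0>1$ and $U>0$. Since $\tau'>\tau$, the last two statements show that $N$ is differentiable at $(V,0)$ as a map into $X_{\tau+2}$. Hence $T_\infty$ has a derivative $T'$ there. It is compact because $T_\infty$ is.

Let $Y=\{\psi\in X_\tau:\psi(0)=0\}\times\mr$. The operator $A(\psi,\theta)=\psi-T'(\psi,\theta)$ from $Y$ to $X_\tau$ is Fredholm of index zero. If $A(\psi,\theta)=0$, there is $\phi\in X_\sigma$ with
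\begin{align*}
-\Delta\phi&=p_0V^{p_0-1}\psi+\theta V^{p_0}\log V,\\
-\Delta\psi&=q_0U^{q_0-1}\phi+\theta U^{q_0}\log U .
\end{align*}
Multiply these equations by $Z_2$ and $Z_1$ respectively, integrate, and add. Integration by parts is allowed since $\sigma+\tau>n-2$. We get
\[
0=\theta\int\big(Z_2V^{p_0}\log V+Z_1U^{q_0}\log U\big)=n\theta\int\Big(\frac{V^{p_0+1}}{(p_0+1)^2}+\frac{U^{q_0+1}}{(q_0+1)^2}\Big).
\]
So $\theta=0$. By \cite{FKP} and evenness, $\psi$ is a multiple of $Z_2$. Since $Z_2(0)\neq0$, we have $\psi=0$. Therefore $A$ is invertible.

\medskip
\noindent{\bf Step 3: the fixed point.}
For $z=(\psi,\theta)\in Y$, the equation $V+\psi=T_L(V+\psi,\theta)$ is equivalent to
\[
z=\Phi_L(z):=A^{-1}\big(T_L(V+\psi,\theta)-V-T'z\big).
\]
By Steps 1 and 2, on a small closed ball of $Y$ we have $\|\Phi_L(z)\|\leq\frac12\|z\|+o(1)$, uniformly as $L\to\infty$. Fix a large $L_0$. By the Leray-Schauder continuation theorem, for each $L_1>L_0$ there is a connected set of fixed points $(L,z)$ in this ball joining $L=L_0$ to $L=L_1$.

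Given a fixed point, put $v=(V+\psi)^L$ and $u=K*v^p$. Then $v=K*u^q$ and $v(0)=V(0)>0$. So $(u,v)$ is a bounded positive solution which is periodic in $x_n$. It is not radial, because radial solutions tend to zero at infinity. Its energy per period is finite, so its energy in $B_R$ is comparable to $R$.

By Theorem \ref{mainthm}, every fixed point has $\theta>0$. The fixed points with $L=L_0$ form a compact set, so they satisfy $\theta\geq\theta_0$ for some $\theta_0>0$. Those with $L=L_1$ tend to zero as $L_1\to\infty$. By connectedness, every $\theta\in(0,\theta_0)$ occurs. This proves Theorem \ref{nonradial}. \qed

\section{Isolated singularities}\label{sec:local}

Let $(u,v)$ be a positive solution in $B_2\setminus\{0\}$, and let $d<1$. A \emph{blow-up sequence} is a sequence $(u_k,v_k)$ of rescalings with centers $x_k\to0$ and scales $\lambda_k\to0$. Since $\lambda_k^{1-d}\mathcal E(1)\to0$, Proposition \ref{rigidity} gives the following principle.
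\begin{itemize}
\item[(R)] If a blow-up sequence converges locally uniformly outside a closed countable set, its limit is zero or a translate of a positive radial solution in $\mr^n\setminus\{0\}$.
\end{itemize}
The main task is to prove that $|x|M(x)$ is bounded. We follow the scheme of Schoen's analysis of isolated blow-up points, as presented in \cite{Li}. We pass to subsequences freely, and we put
\[
w(r)=r^\alpha\bar u(r),\qquad X(r)=-r\bar u'(r)/\bar u(r),\qquad \Gamma(x)=|x|^{2-n}.
\]
The quantities $w_k$, $X_k$ and $M_k$ are defined in the same way from $u_k$. The first lemma is needed only for critical pairs.

\begin{lemma}\label{neck}
Let $d=0$. Suppose that a blow-up sequence is smooth in $B_2\setminus\{0\}$, that $u_k\to0$ locally uniformly there, and that the flux of $W$ through $\partial B_1$ vanishes for each $k$. Then, along a subsequence, either $X_k(1)\to0$, or $X_k(1)\to n-2$ and $u_k/\bar u_k(1)\to\Gamma$ in $L^1_\loc(\mr^n)$.
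\end{lemma}

\begin{proof}
The positive superharmonic functions $u_k/\bar u_k(1)$ and $v_k/\bar v_k(1)$ converge in $L^1_\loc(\mr^n)$ to superharmonic functions $U$ and $V$. By Lemma \ref{comparison} and \eqref{lower}, they also converge in $C^1_\loc(B_2\setminus\{0\})$, the function $U$ is harmonic there, and $\bar u_k(1)^q/\bar v_k(1)\to\kappa\in[0,\infty)$.

Write $U=a\Gamma+h$, where $a\geq0$, and $h\geq0$ is superharmonic in $\mr^n$ and harmonic in $B_2$. Write $V=c_0+b\Gamma+K*\mu$, where $c_0,b\geq0$ and $\mu(\{0\})=0$. By Fatou's lemma, $\mu\geq\kappa U^q\,\ud x$, with equality in $B_2$. If $a=0$, then $X_k(1)\to0$. So let $a>0$. It suffices to show that $h\equiv0$.

Define
\[
\mathcal B_r(\phi,\psi)=\frac1{(n-2)|\mathbb S^{n-1}|}\int_{\partial B_r}\big(2r\phi_r\psi_r-r\nabla\phi\cdot\nabla\psi+\alpha\phi\psi_r+\beta\psi\phi_r\big).
\]
By Lemma \ref{pohozaev}, the flux of $W$ through $\partial B_r$ vanishes for $0<r<2$. Divide it by $\bar u_k(1)\bar v_k(1)$, and note that $v_k^{p+1}\leq CM_k^2u_kv_k$. In the limit,
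\begin{equation}\label{limitflux}
\mathcal B_r(U,V)+\frac{\kappa r^n}{(n-2)(q+1)}\,\overline{U^{q+1}}(r)=0 .
\end{equation}
Since $\alpha+\beta=n-2$, a direct calculation gives $\mathcal B_r(h,\Gamma)=-\alpha h(0)$ and
\[
\mathcal B_r(\Gamma,V)=-\beta\Big(\bar V(r)+\frac{r\bar V'(r)}{n-2}\Big)=-\beta\Big(c_0+\int_{|y|>r}K\,\ud\mu\Big).
\]
If $\kappa>0$, then $\Gamma^q$ is locally integrable, so $(n-2)q<n$. In all cases, therefore, $V-b\Gamma$ and its gradient are $o(|x|^{1-n})$ at the origin. Hence $\mathcal B_r(h,V-b\Gamma)\to0$ as $r\to0$. For the same reason, and because $(n-2)q-2=\beta(q+1)$, the second term of \eqref{limitflux} equals
\[
\beta a\int_{|y|>r}K\,\kappa(a\Gamma)^q\,\ud y+o(1).
\]
Letting $r\to0$ in \eqref{limitflux}, we obtain
\[
\beta a\Big(c_0+\int K\,\big(\ud\mu-\kappa(a\Gamma)^q\,\ud y\big)\Big)+\alpha b\,h(0)=0 .
\]
All terms are non-negative. If $h\not\equiv0$, then $h>0$. This forces $b=c_0=0$ and $\mu=\kappa(a\Gamma)^q\,\ud x$. Since $\mu\geq\kappa U^q\,\ud x$, we get $\kappa=0$. Then $V\equiv0$, which contradicts $\bar V(1)=1$.
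\end{proof}

\begin{lemma}\label{single}
Let $0\leq d<1$, $\delta>0$ and $z_k\to z$. Suppose that a blow-up sequence is smooth in $B_{8\delta}(z_k)$, that $|x-z_k|M_k\leq C$ there, and that $\sup_{B_\delta(z_k)}u_k\to\infty$. Then the following holds along a subsequence.
\begin{enumerate}
\item[(a)] If $d>0$, the limit of $u_k$ in $B_\delta(z)\setminus\{z\}$ is unbounded near $z$.
\item[(b)] If $d=0$, then $u_k/\varepsilon_k\to\Gamma(\cdot-z)$ in $L^1_\loc(\mr^n)$ for some $\varepsilon_k\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_k$ be a maximum point of $u_k$ in $\overline{B_{7\delta}(z_k)}$, and put $l_k=1/M_k(y_k)$. Then $l_k\to0$ and $|y_k-z_k|\leq Cl_k$. So $|x-y_k|M_k\leq2C$ in $B_{6\delta}(y_k)$. Translate so that $y_k=0$. By (R), the rescalings with scale $l_k$ converge to a radial entire solution centered at the origin.

(a) By Proposition \ref{radial}(b), this limit satisfies $w>U_*/2$ on some interval $[R,\infty)$. Let $s_k$ be the largest $s\leq\delta$ such that $w_k\geq U_*/2$ on $[Rl_k,s]$. Then $s_k/l_k\to\infty$. Suppose that $s_k\to0$. Rescaling by $s_k$ gives a limit in $\mr^n\setminus\{0\}$ with $w\geq U_*/2$ on $(0,1]$ and $w(1)=U_*/2$. This limit is singular at the origin. By (R) and Proposition \ref{radial}(b), it equals $(u_*,v_*)$, for which $w\equiv U_*$. This is a contradiction. So $s_k$ stays away from zero, and (a) follows.

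(b) Fix $\gamma\in(\alpha,n-2)$. By \eqref{decay}, the limit satisfies $X>\gamma$ on some interval $[R,\infty)$. Let $s_k$ be the largest $s\leq\delta$ such that $X_k\geq\gamma$ on $[Rl_k,s]$. Then $s_k/l_k\to\infty$ and $w_k(s_k)\leq C(l_k/s_k)^{\gamma-\alpha}\to0$. By Lemma \ref{comparison}(b), the rescalings with scale $s_k$ tend to zero locally uniformly in $B_2\setminus\{0\}$. They are smooth in $B_2$, so their flux vanishes. Since $X_k(s_k)\geq\gamma$, the second alternative of Lemma \ref{neck} holds. In particular $X_k(s_k)>\gamma$ for large $k$, so $s_k=\delta$. This gives (b).
\end{proof}

\begin{lemma}\label{dichotomy}
Every blow-up sequence with centers $x_k=0$ has a subsequence for which one of the following holds, with $S=\{0\}$.
\begin{enumerate}
\item[(A)] The functions $u_k$ are locally uniformly bounded in $\mr^n\setminus S$.
\item[(B)] We have $d\geq0$, and there is $z\notin S$ such that $u_k\to u_*(\cdot-z)$ if $d>0$, while $u_k/\varepsilon_k\to\Gamma(\cdot-z)$ with $\varepsilon_k\to0$ if $d=0$. The convergence holds in $L^1_\loc(\mr^n)$, and in $C^1_\loc$ outside $S\cup\{z\}$.
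\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} If $d<0$, let $\mathcal C=\emptyset$. Otherwise, let $\mathcal C$ be a maximal set of critical points of $u$ in $\overline{B_1}\setminus\{0\}$ such that
\begin{equation}\label{separation}
|x-y|\max\{M(x),M(y)\}\geq1\qquad\text{for distinct }x,y\in\mathcal C .
\end{equation}
This set can accumulate only at the origin. We claim that
\begin{equation}\label{distbound}
\dist(x,\mathcal C\cup\{0\})\,M(x)\leq C\qquad\text{in }B_1\setminus\{0\}.
\end{equation}
If not, there are $y_k\to0$ with $\delta_kM(y_k)\to\infty$, where $2\delta_k=\dist(y_k,\mathcal C\cup\{0\})$. Apply Lemma \ref{doubling} to $M$ on $\overline{B_{\delta_k}(y_k)}$, and rescale about the resulting points $x_k$ with scales $1/M(x_k)$. By (R), the limit is a positive radial entire solution. For $d<0$ this contradicts Proposition \ref{radial}(a).

For $d\geq0$, the limit has a strict maximum. So $u$ has critical points $x_k'\in B_{\delta_k}(y_k)$ with $\delta_kM(x_k')\to\infty$. For large $k$, the point $x_k'$ can be added to $\mathcal C$, contrary to maximality. This proves \eqref{distbound}, and it proves the lemma when $d<0$.

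\emph{Step 2.} Let $d\geq0$. Consider a blow-up sequence with either $x_k=0$ and $S=\{0\}$, or $|x_k|/\lambda_k\to\infty$ and $S=\emptyset$. Suppose that the rescaled copies of $\mathcal C$ are uniformly separated on each compact subset of $\mr^n\setminus S$. We show that (A) or (B) holds.

The rescaled sets converge to a locally finite subset $\Sigma$ of $\mr^n\setminus S$. By \eqref{distbound}, the sequence converges outside $\Sigma\cup S$. If (A) fails, Lemma \ref{single} applies at some $z\in\Sigma$. Together with (R) and Proposition \ref{radial}(b), it gives the convergence in $L^1_\loc$ stated in (B). Blow-up at a second point of $\Sigma$ would give an incompatible limit. So $u_k$ is locally bounded outside $S\cup\{z\}$. Lemma \ref{comparison} and elliptic estimates then give convergence in $C^1_\loc$.

\emph{Step 3.} For $x\in\mathcal C$, let $\rho(x)=\dist(x,\mathcal C\setminus\{x\})$. By Step 2, it suffices to prove that $\rho(x)\geq c|x|$. Suppose that $\rho(y_k)/|y_k|\to0$, so that $y_k\to0$. Apply Lemma \ref{doubling} to $1/\rho$ on $\mathcal C\cap\overline{B_{|y_k|/2}(y_k)}$. Rescale about the resulting points $x_k$ with scales $\rho(x_k)$. Then Step 2 applies with $S=\emptyset$.

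Each $u_k$ has a critical point at the origin and another on the unit sphere. By \eqref{separation}, $u_k\geq1$ at one of them. In case (A), the limit is a positive radial entire solution with two critical points. In case (B), the limit has a critical point different from $z$. Both are impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Since $u$ is positive and superharmonic, $w(r)$ and $w(r')$ are comparable when $r$ and $r'$ are comparable and small. Note also that spherical means converge in both cases of Lemma \ref{dichotomy}. We first prove the following claim:
\begin{equation}\label{claim}
\liminf_{r\to0}w=0\ \Longrightarrow\ \lim_{r\to0}w=0,\ \text{and $w$ is non-decreasing near $0$ if }d=0 .
\end{equation}

\medskip
\noindent{\bf Case (1): $d\neq0$.}
Suppose that $\limsup_{r\to0}w>\varepsilon$, where $0<\varepsilon<U_*$. Then there are intervals $[r_k,r_k']$ with $r_k'\to0$ and $r_k'/r_k\to\infty$, such that $w\leq\varepsilon$ on them and $w=\varepsilon$ at their endpoints.

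If $d>0$, we blow up with scales $r_k$. The limit is non-zero and satisfies $w\leq\varepsilon$ on $[1,\infty)$. This contradicts (R) and Proposition \ref{radial}(b).

If $d<0$, we blow up with scales $r_k'$. The limit is non-zero, is smooth off the origin, and satisfies $w\leq\varepsilon$ on $(0,1]$. This contradicts (R) and Proposition \ref{radial}(a).

\medskip
\noindent{\bf Case (2): $d=0$.}
Suppose that there is no interval $(0,r)$ on which $w$ is non-decreasing. Given a small $s$, choose $t<s$ with $w(t)/w(s)$ as small as we like. Then choose $t''<t'<t$ with $w(t'')>w(t')$. The minimum of $w$ on $[t'',s]$ is attained at an interior point, which is much smaller than $s$. In this way we find $r_k\to0$ with
\[
w(r_k)\to0,\qquad w'(r_k)=0,\qquad w\geq w(r_k)\ \text{ on }[r_k,kr_k].
\]
Blow up with scales $r_k$. In case (B), we have $w_k(r)/\varepsilon_k\to r^\alpha\max\{r,|z|\}^{2-n}$. This limit tends to zero as $r\to\infty$, contrary to the third property.

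So (A) holds. By Lemma \ref{comparison}, $(u_k,v_k)\to0$ in $C^1_\loc(\mr^n\setminus\{0\})$. The flux of $W$ through $\partial B_r$ is independent of $r$ and invariant under scaling, so it is zero. Lemma \ref{neck} now shows that $X(r_k)$ tends to $0$ or to $n-2$. But $w'(r_k)=0$ means $X(r_k)=\alpha$. This contradiction completes the proof of \eqref{claim}.

\medskip
Suppose that case (B) of Lemma \ref{dichotomy} occurs for some sequence of scales. The form of the limit shows that $\liminf_{r\to0}w=0$. It also shows that $w$ does not tend to zero if $d>0$, and that $w$ is not non-decreasing near zero if $d=0$. This contradicts \eqref{claim}. Hence (A) always holds, and $u\leq C|x|^{-\alpha}$ near the origin.

If $w\to0$, the singularity is removable by Lemma \ref{comparison}(b) and (c). So \eqref{claim} gives $w\geq c>0$ near zero. The two-sided bounds follow from Lemma \ref{comparison} and \eqref{lower}. Every blow-up limit with center $0$ satisfies the same bounds in all of $\mr^n\setminus\{0\}$. By (R), it is radial about the origin, which gives the asymptotic symmetry. If $d\neq0$, Proposition \ref{radial} shows that every such limit equals $(u_*,v_*)$.
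\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} S. N. Armstrong and B. Sirakov, \emph{Nonexistence of positive supersolutions of elliptic equations via the maximum principle}, Comm. Partial Differential Equations 36 (2011), 2011--2047.

\bibitem{BV} M.-F. Bidaut-V\'eron and L. V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991), 489--539.

\bibitem{Br} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000), 157--204.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. 218 (2019), 889--977.

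\bibitem{DFM} M. del Pino, P. Felmer and M. Musso, \emph{Two-bubble solutions in the super-critical Bahri-Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003), 113--145.

\bibitem{FKP} R. L. Frank, S. Kim and A. Pistoia, \emph{Non-degeneracy for the critical Lane-Emden system}, Proc. Amer. Math. Soc. 149 (2021), 265--278.

\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981), 525--598.

\bibitem{GHPY} Y. Guo, Y. Hu, S. Peng and T. Yuan, \emph{Classification of positive solutions to the critical Lane-Emden system}, arXiv:2610.27875.

\bibitem{HJZZ} X. Huang, Y. Jiang, F. Zhou and X. Zhou, \emph{Delaunay classification of positive singular solutions to the critical Lane-Emden system}, arXiv:2611.09029.

\bibitem{HV} J. Hulshof and R. C. A. M. van der Vorst, \emph{Asymptotic behaviour of ground states}, Proc. Amer. Math. Soc. 124 (1996), 2423--2431.

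\bibitem{LLW} K. Li, M. Li and J. Wei, \emph{On a new region for the Lane-Emden conjecture in higher dimensions}, arXiv:2510.06613.

\bibitem{Li} Y. Y. Li, \emph{Prescribing scalar curvature on $S^n$ and related problems, Part I}, J. Differential Equations 120 (1995), 319--410.

\bibitem{LWX} Y. Y. Li, J. Wei and H. Xu, \emph{Multi-bump solutions of $-\Delta u=K(x)u^{\frac{n+2}{n-2}}$ on lattices in $\mr^n$}, J. Reine Angew. Math. 743 (2018), 163--211.

\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, Part 1}, Rev. Mat. Iberoamericana 1 (1985), 145--201.

\bibitem{M1} E. Mitidieri, \emph{A Rellich type identity and applications}, Comm. Partial Differential Equations 18 (1993), 125--151.

\bibitem{M2} E. Mitidieri, \emph{The Lane-Emden conjecture via the Rellich identity and De Giorgi-Stampacchia truncations}, arXiv:2612.18920.

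\bibitem{O} OpenAI, \emph{The subcritical H\'enon-Lane-Emden conjecture}, preprint, September 24, 2026, \url{https://github.com/openai/math}.

\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007), 555--579.

\bibitem{SZ1} J. Serrin and H. Zou, \emph{Non-existence of positive solutions of Lane-Emden systems}, Differential Integral Equations 9 (1996), 635--653.

\bibitem{SZ2} J. Serrin and H. Zou, \emph{Existence of positive solutions of the Lane-Emden system}, Atti Sem. Mat. Fis. Univ. Modena 46 (1998), suppl., 369--380.

\bibitem{S} P. Souplet, \emph{The proof of the Lane-Emden conjecture in four space dimensions}, Adv. Math. 221 (2009), 1409--1427.

\bibitem{XY} M. Xu and H. Yang, \emph{Isolated singularities of weak solutions to the quasilinear Lane-Emden equation}, arXiv:2611.30803.

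\bibitem{Z} H. Zou, \emph{Symmetry of positive solutions of $\Delta u+u^p=0$ in $\mr^n$}, J. Differential Equations 120 (1995), 46--88.

\end{thebibliography}

\end{document}
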